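\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill\rule{3mm}{3mm}\par\medskip}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{\bf Chromatic-choosable and nearly chromatic-choosable line graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a multigraph $G$, let $\Delta(G)$, $\chi'(G)$ and $ch'(G)$ be its maximum degree, chromatic index and list chromatic index. The list colouring conjecture states that $ch'(G)=\chi'(G)$, and Kahn showed that $ch'(G)=(1+o(1))\chi'(G)$. This paper proves that for every $\eps>0$, the conjecture holds for all multigraphs with $\chi'(G)\ge(1+\eps)\Delta(G)$ and sufficiently large maximum degree. It also proves that every multigraph with $\chi'(G)=k$ has $ch'(G)\le k+O(k^{2/3}\log^{5/3}k)$. The latter bound holds for the Alon--Tarsi number of the line graph as well.

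\medskip
\noindent{\bf Keywords:} list colouring conjecture, chromatic-choosable graph, multigraph, Alon--Tarsi number.
\end{abstract}

\section{Introduction}

Multigraphs in this paper are finite and loopless. An edge colouring is \emph{proper} if edges with a common end get different colours. The \emph{chromatic index} $\chi'(G)$ is the least number of colours in a proper edge colouring of $G$. The \emph{list chromatic index} $ch'(G)$ is the least $k$ such that, whenever each edge $e$ is given a list $L(e)$ of $k$ colours, the edges can be properly coloured from their lists. Thus the line graph of $G$ is \emph{chromatic-choosable} exactly when $ch'(G)=\chi'(G)$.

The \emph{list colouring conjecture} (see \cite{BH}) says that this equality always holds. Galvin \cite{Galvin} proved it for bipartite multigraphs. It is also known for some multigraphs with restricted odd cycles, such as those whose line graph is perfect \cite{PW} and those whose underlying simple graph is bipartite plus one edge \cite{PT}. Its analogue for total colouring was recently disproved \cite{Noel}. For simple graphs, H\"aggkvist and Janssen \cite{HJ} proved that $ch'\le\Delta+O(\Delta^{2/3}\sqrt{\log\Delta})$, and Molloy and Reed \cite{MR} reduced the error term to $O(\sqrt\Delta\log^4\Delta)$. The chromatic index of a multigraph can be as large as $3\Delta/2$. For multigraphs in general, the best published asymptotic result that we know of is due to Kahn \cite{Kahn}.

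\begin{theorem}\label{thm-kahn}
Multigraphs satisfy $ch'(G)\le(1+o(1))\chi'(G)$ as $\chi'(G)\to\infty$.
\end{theorem}

Weakenings of the conjecture can be phrased in terms of $\lambda$-choosability \cite{Zhu}. Here $\lambda=\{k_1,\ldots,k_q\}$, the colours are split into $q$ sets, and every list is required to have $k_i$ colours in the $i$th set. Zhu and Zhu \cite{ZZ} record as open whether the line graph of $G$ is $\lambda$-choosable when $\lambda$ consists of one $3$ and $\chi'(G)-3$ ones.

We prove the conjecture itself for large maximum degree, whenever the ratio $\chi'/\Delta$ is bounded away from $1$.

\begin{theorem}\label{thm-main}
For every $\eps>0$ there is $\Delta_0$ such that every multigraph $G$ with $\Delta(G)\ge\Delta_0$ satisfies
$$ch'(G)\le\max\{\chi'(G),(1+\eps)\Delta(G)\}.$$
In particular, if $\chi'(G)\ge(1+\eps)\Delta(G)$, then $ch'(G)=\chi'(G)$.
\end{theorem}

Theorem \ref{thm-main} contains Theorem \ref{thm-kahn}. It also gives a positive answer to the question in \cite{ZZ} for the multigraphs in its last sentence. It does not settle the conjecture, or that question, when $\chi'=(1+o(1))\Delta$, and this range includes the simple graphs.

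In the remaining range we obtain a polynomial error term. The \emph{graph polynomial} of a graph is the product of $x_u-x_v$ over its edges $uv$. The \emph{Alon--Tarsi number} is the least $k$ such that this polynomial has a monomial with all exponents less than $k$. It is an upper bound for the choice number \cite{AT} and for the on-line choice number \cite{Schauz}.

\begin{theorem}\label{thm-error}
If $G$ is a multigraph with $\chi'(G)=k\ge2$, then the line graph of $G$ has Alon--Tarsi number at most $k+O(k^{2/3}\log^{5/3}k)$. The same bound therefore holds for $ch'(G)$.
\end{theorem}

Section \ref{sec-bip} treats unions of few bipartite multigraphs. Section \ref{sec-gen} decomposes an arbitrary multigraph into such a union, which gives Theorem \ref{thm-error}. Section \ref{sec-exact} removes the error term when $\Delta\le(1-\eps)k$. Auxiliary notation is local to each section.

Splitting into bipartite graphs was used for list edge colouring in \cite{HJ}, and signs of edge colourings in \cite{EG}. We need a congruence of Glynn \cite{Glynn}, which Jafari \cite{Jafari} has applied to other cases of the conjecture. Random interchanges along alternating paths appear in \cite{CVZ}. We do not use Theorem \ref{thm-kahn}. We use Chernoff's bound and the local lemma in their standard forms \cite{AS}.

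For $U\subseteq V(G)$, let $e(U)$ be the number of edges with both ends in $U$. Let $\Gamma(G)$ be the maximum of $2e(U)/(|U|-1)$ over sets $U$ of odd size at least $3$. Clearly $\Gamma(G)\le\chi'(G)$. The following converse is a consequence of the bounds in \cite{CYZ,Scheide}.

\begin{theorem}\label{thm-scheide}
Every multigraph satisfies $\chi'\le\max\{\Delta+\sqrt\Delta,\lceil\Gamma\rceil\}$.
\end{theorem}

\section{The case of few bipartite subgraphs}\label{sec-bip}

Order the edges of $G$, and let
$$Q_G=\prod_{v\in V(G)}\ \prod_{e<e'\text{ incident with }v}(x_{e'}-x_e).$$
For a function $f$ on $E(G)$, we say $G$ is \emph{$f$-good} if $Q_G$ has a monomial in which each $x_e$ has exponent less than $f(e)$. The graph polynomial of the line graph divides $Q_G$, so it then has such a monomial too. By \cite{AT}, $G$ can then be coloured from any lists with $|L(e)|\ge f(e)$. The aim of this section is the following lemma.

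\begin{lemma}\label{lem-bip}
There is an absolute constant $C$ with the following property. Assume $G$ is the edge-disjoint union of bipartite multigraphs $B_1,\ldots,B_q$. For an edge $e=uv$, let $f(e)=Cq+\sum_j\Delta(B_j)$, where the sum is over those $j$ for which $B_j$ has an edge incident with $u$ or $v$. Then $G$ is $f$-good.
\end{lemma}

The next theorem is Glynn's congruence \cite{Glynn}.

\begin{theorem}\label{thm-glynn}
Let $p$ be a prime and let $\Lambda$ be an $m\times m$ matrix of non-negative integers whose row and column sums are all $p-1$. Put $\Lambda!=\prod\Lambda_{ij}!$. Then the coefficient of $\prod z_{ij}^{\Lambda_{ij}}$ in $\det(z_{ij})^{p-1}$ is congruent to $(-1)^m/\Lambda!$ modulo $p$.
\end{theorem}

For a proper edge colouring $\psi$ by integers, let $\sgn(\psi)$ be the sign of $Q_G$ at $x_e=\psi(e)$. The \emph{palette} of a vertex is the set of colours on its edges.

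\begin{claim}\label{clm-sign}
Assume $B$ is bipartite, $\Delta(B)\le D$ and $D+1$ is a prime. Then there are sets $S(v)\subseteq[D]$ such that the sum of $\sgn(\psi)$ over all proper edge colourings of $B$ with palettes $S(v)$ is non-zero.
\end{claim}

\begin{proof}
Assume first that $B$ is $D$-regular. Identify each part with $[m]$, and let $\Lambda$ be the biadjacency matrix. The colour classes of a proper $D$-edge colouring $\psi$ define permutations $\pi_1,\ldots,\pi_D$ of $[m]$.

For an edge $e$ from $i$ to $j$, map $(i,\psi(e))$ to $(j,\psi(e))$. This is a permutation of $[m]\times[D]$ with sign $\prod_c\sgn(\pi_c)$. Now replace $\psi(e)$, at each end of $e$, by the rank of $e$ among the edges at that end. This multiplies the sign by $\sgn(\psi)$, and the new permutation does not depend on $\psi$. So $\sgn(\psi)=\pm\prod_c\sgn(\pi_c)$, with a fixed sign. Each sequence of permutation matrices with sum $\Lambda$ comes from exactly $\Lambda!$ colourings. By Theorem \ref{thm-glynn}, $\sum_\psi\sgn(\psi)\equiv\pm1\pmod{D+1}$.

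In general, embed $B$ in a $D$-regular bipartite multigraph and put the new edges last in the order. For some colouring of the new edges, the signs of its extensions have a non-zero sum. This colouring determines the palettes in $B$. It also determines the ratio between the sign of an extension and the sign of its restriction to $B$.
\end{proof}

\noindent{\bf Proof of Lemma \ref{lem-bip}.}
By Schnirelmann's theorem \cite{Schn}, there is $s_0$ such that every integer greater than $1$ is a sum of at most $s_0$ primes. Apply this to $\Delta(B_j)+s_0$. By K\"onig's edge colouring theorem, $B_j$ splits into at most $s_0$ subgraphs of maximum degree at most $p_i-1$, where the $p_i$ are primes and $\sum(p_i-1)\le\Delta(B_j)+s_0$. So we may assume that $\Delta(B_j)\le D_j$ with $D_j+1$ prime, and prove the lemma with $D_j$ in place of $\Delta(B_j)$ and with $C=1$.

Let $k=\sum D_j$, and split $[k]$ into consecutive intervals $I_j$ of size $D_j$. Order the edges so that those of $B_i$ precede those of $B_j$ when $i<j$. Claim \ref{clm-sign} gives palettes $S_j(v)\subseteq I_j$ for $B_j$. Let $S(v)=\bigcup_jS_j(v)$, and let $\Psi$ be the set of proper edge colourings of $G$ with palettes $S(v)$.

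Fix distinct reals $z_1,\ldots,z_q$. For an edge $e=uv$ of $B_j$, let $T_e$ be the union of those $I_i$ for which $B_i$ has no edge incident with $u$ or $v$. Define
$$g_e(x)=\frac{\prod_{i<j}(x-z_i)}{\prod_{c\in T_e}(x-y_c)},\qquad
Z(y_1,\ldots,y_k)=\sum_{\psi\in\Psi}\sgn(\psi)\prod_eg_e(y_{\psi(e)}).$$
Consider the point where $y_c=z_j$ for all $c\in I_j$. No denominator vanishes there, since $\psi(e)\notin T_e$. In a non-zero term, every edge of $B_j$ has its colour in $I_j\cup\cdots\cup I_q$. Every $\psi\in\Psi$ uses colours of $I_j$ on exactly $|E(B_j)|$ edges. Hence, in a non-zero term, each $B_j$ is coloured from $I_j$. So the value of $Z$ at this point is a non-zero multiple of the product of the sums in Claim \ref{clm-sign}. By continuity we can choose distinct $y_1,\ldots,y_k$ with $Z\ne0$.

Let $P(x)=\prod_c(x-y_c)$ and $h_v(x)=\prod_{c\notin S(v)}(x-y_c)$. For $e=uv\in E(B_j)$, the product $g_eh_uh_v$ is a polynomial of degree $j-1+2k-d(u)-d(v)-|T_e|$. It vanishes at $y_c$ unless $c\in S(u)\cap S(v)$. Put $F=Q_G\prod_{e=uv}(g_eh_uh_v)(x_e)$, and consider
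$$\sum_{\psi:E(G)\to[k]}\frac{F\big((y_{\psi(e)})_e\big)}{\prod_eP'(y_{\psi(e)})}.$$
Only colourings in $\Psi$ contribute. On $\Psi$, each of $\sgn(\psi)Q_G$, $\prod h_uh_v$ and $\prod P'$ is a non-zero constant determined by the palettes. So the sum is a non-zero multiple of $Z$.

By Lagrange interpolation, $\sum_cy_c^i/P'(y_c)=0$ for $0\le i<k-1$. Therefore $F$ has a monomial with all exponents at least $k-1$. Hence $Q_G$ has a monomial whose exponents satisfy
$$\alpha_e\ge d(u)+d(v)-k+|T_e|-j\qquad(e=uv\in E(B_j)).$$
Replacing each $x_e$ by $1/x_e$ and multiplying by $\prod x_e^{d(u)+d(v)-2}$ changes $Q_G$ only by a sign. So $Q_G$ also has a monomial with exponents $d(u)+d(v)-2-\alpha_e<k-|T_e|+q$. \hfill\rule{3mm}{3mm}

\section{The general case}\label{sec-gen}

In view of Lemma \ref{lem-bip}, Theorem \ref{thm-error} follows from the next lemma.

\begin{lemma}\label{lem-dec}
Assume $\chi'(G)\le k$ and $k\ge2$. Then $G$ is the edge-disjoint union of $O(k^{2/3}\log^{5/3}k)$ bipartite multigraphs whose maximum degrees sum to at most $k+O(k^{2/3}\log^{5/3}k)$.
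\end{lemma}

Each subgraph will consist of a matching, taken with high multiplicity, together with other edges on the vertices missed by that matching. We may assume that $k$ is large. Let $\ell=\log_2k$, choose $N=2^n$ with $k^{2/3}\ell^{5/3}\le N<2k^{2/3}\ell^{5/3}$, and put
$$s=\lceil400\ell^{3/2}\sqrt N\rceil,\qquad R=(\ell+2)s,\qquad d=\lceil k/(N-R)\rceil .$$
Note that $n+1\le\ell$ and $R=o(N)$.

Write the multiplicity of each pair $uv$ as $d(h_{uv}+x_{uv})$, where $h_{uv}$ is an integer and $0\le x_{uv}<1$. Let $H$ be the multigraph with multiplicities $h_{uv}$. The remaining $dx_{uv}$ edges between $u$ and $v$ are called \emph{light}. Both $\Delta(H)$ and $\Gamma(H)$ are at most $k/d\le N-R$. By Theorem \ref{thm-scheide}, $H$ has a proper edge colouring with colour set $\{0,1\}^n$. A vertex $v$ misses $m_v=N-d_H(v)$ colours, which we call its \emph{tokens}, and
\begin{equation}\label{eq-room}
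\sum_ux_{uv}\le m_v-R .
\end{equation}

We recolour $H$ in rounds. In round $j\le n$, pair up the colours that differ only in coordinate $j$. For each pair, interchange the two colours on each path component of their union, independently with probability $1/2$. An interchange moves one token at each end of the path, and we say that these two ends are \emph{tied}. In round $n+1$, give each token an independent random last coordinate, its \emph{side}.

At the end, the tokens of $v$ form a subset $T_v$ of $\Omega=\{0,1\}^{n+1}$. Let $F_v$ be the set of colours then missed by $v$. Let $\overline T_v$ be obtained from $T_v$ by changing all sides.

Orient each pair with $x_{uv}>0$ as an arc $uv$ with $m_u\ge m_v$. Let $x^+(u)$ and $x^-(u)$ be the sums of $x$ over the arcs leaving and entering $u$. For an arc $uv$, put $\beta_v=s/m_v\le1$ and $c_{uv}=m_um_v/(2N)$. Define $y_i(uv)=(1+\beta_v)/c_{uv}$ if $u$ and $v$ have tokens of colour $i$ on opposite sides, and $y_i(uv)=0$ otherwise. The arc is \emph{entangled} if $u$ and $v$ were tied more than $sm_u/(48N)$ times.

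For $x=2^b/d<1$, let $O_x(u)$ be the set of out-neighbours $v$ of $u$ such that $2^b$ occurs in the binary expansion of $dx_{uv}$. There are at most $\ell$ such values of $x$.

\begin{claim}\label{clm-good}
There is an outcome in which the following hold for every vertex $u$.
\begin{itemize}
\item[(a)] If the arc $uv$ is not entangled, then $\sum_iy_i(uv)\ge1+\beta_v/2$.
\item[(b)] For each $x$, each $S\subseteq O_x(u)$ and each $I\subseteq F_u$, put
$$Y(S,I)=x\sum_{v\in S}\sum_{i\in I}y_i(uv),\qquad B=x\sum_{v\in S}\beta_v,\qquad \iota=|I|/m_u.$$
Then $|Y(S,I)-(x|S|+B)\iota|\le(\iota B+\iota s+\min\{B,s\})/10$.
\item[(c)] For each $i\in F_u$, the sum of $x_{wu}y_i(wu)$ over the arcs $wu$ is at most $(x^-(u)+2s)/m_u$.
\end{itemize}
\end{claim}

Fix $u$, and let $X$ consist of $u$ and its neighbours along light edges. To study $X$ in isolation, we let an adversary choose the ties. In each round $j\le n$, knowing the past, and for each pair of colours, the adversary picks disjoint ties among the vertices of $X$ that miss exactly one of the two colours. Each tie, and each such vertex left untied, gets its own fair coin. The coin decides whether the corresponding tokens move.

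Toss in advance all coins that $u$ might use: one for each round and pair of colours, and one for each colour in the last round. These determine $T_u$, and we condition on them.

A \emph{$j$-cell} is a subset of $\Omega$ with prescribed first $j$ coordinates. After round $j$, each token stays in one $j$-cell. For a function $a(v,\omega)\ge0$ on $(X-\{u\})\times\Omega$, define
$$Z=\sum_{v\ne u}\sum_{\omega\in T_v}a(v,\omega),\qquad
Z_r=\sum_{v\ne u}\frac{m_v}{2N}\sum_{\omega\in\Omega}a(v,\omega)^r\quad(r=1,2).$$
For each tie between $u$ and a vertex $v$, in round $j$ say, take the mean of $a(v,\cdot)$ on the $(j-1)$-cell of the token involved. Let $D$ be the sum of these means. In one round, the number of ties at $u$ within a cell is at most the size of the cell. Hence
\begin{equation}\label{eq-drift}
D\le\ell h\max a\quad\text{if all $a(v,\cdot)$ vanish outside one set of size $h$.}
\end{equation}

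\begin{claim}\label{clm-tail}
If $\lambda,t>0$ and $6\ell\lambda\max a\le1$, then against any adversary,
$$\Pr\big(|Z-Z_1|>3\ell\lambda Z_2+2D+t\big)\le2e^{-\lambda t}.$$
\end{claim}

\begin{proof}
Fix a sign, and let $f_j=\pm\lambda a+3(n+1-j)\lambda^2a^2$. Then $|f_j|\le\frac32\lambda a$. Let $A_j$ be the sum, over all tokens of vertices $v\ne u$, of the mean of $f_j(v,\cdot)$ on the $j$-cell of the token. Thus $A_{n+1}=\pm\lambda Z$ and $A_0\le\pm\lambda Z_1+3\ell\lambda^2Z_2$.

Consider one token in round $j$. Let $\bar a$ and $\overline{a^2}$ be the means of $a$ and $a^2$ on its $(j-1)$-cell. Its contribution changes by $-3\lambda^2\overline{a^2}\pm\delta$, where the sign depends on which half of the cell it enters. Here $|\delta|\le\frac32\lambda\bar a$ and $\delta^2\le\frac94\lambda^2\overline{a^2}$.

If a vertex misses both colours of a pair, the two terms $\pm\delta$ cancel. The terms $\pm\delta$ of tokens tied to $u$ sum to at most $2\lambda D_j$, where $D_j$ is the part of $D$ arising in round $j$. All other terms are governed by independent fair coins, each of which controls at most two tokens. Since $\cosh(\delta\pm\delta')\le\exp(\delta^2+\delta'^2)$, the expectation of $\exp(A_j-2\lambda D_j)$ given the past is at most $\exp(A_{j-1})$. So
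$$\mathbb E\exp(\pm\lambda Z-2\lambda D)\le\exp(\pm\lambda Z_1+3\ell\lambda^2Z_2).$$
Now apply Markov's inequality.
\end{proof}

\noindent{\bf Proof of Claim \ref{clm-good}.}
Put $\rho=s^2/(4800\ell N)\ge33\ell^2$. We first bound the probability of failure at $u$ against any adversary, by three applications of Claim \ref{clm-tail}.

For (a), let $a(v,\cdot)$ be the indicator of $\overline T_u$, and let $a$ vanish at other vertices. Then $Z_1=Z_2=c_{uv}$. If $uv$ is not entangled, then $D\le\beta_vc_{uv}/24$. Take $\lambda=\beta_v/(36\ell)$ and $t=\beta_vc_{uv}/12$. Then $\lambda t\ge s^2/(864\ell N)\ge\rho$. Outside the exceptional event, $Z\ge(1-\beta_v/4)c_{uv}$, which gives (a).

For (b), assume $S$ and $I$ are non-empty. Let $a(v,\omega)=x(1+\beta_v)/c_{uv}$ when $v\in S$ and $\omega$ is an element of $\overline T_u$ with colour in $I$, and let $a=0$ otherwise. Then $Z=Y(S,I)$, $Z_1=(x|S|+B)\iota$, and
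$$a(v,\omega)\le\frac{4xN}{m_us}\beta_v,\qquad Z_2\le\frac{8xN}{m_us}\iota B.$$
By (\ref{eq-drift}), $2D\le8\ell N\iota/s\le\iota s/20$. Take
$$\lambda=\frac{m_us}{240\ell xN},\qquad t=\frac{\iota s}{20}+\frac{\min\{B,s\}}{10}.$$
Then $3\ell\lambda Z_2\le\iota B/10$ and $\lambda\iota s/20\ge\rho|I|$. We have $\lambda B/10\ge\rho|S|$ because $m_u\ge m_v$, and $\lambda s/10\ge\rho|S|$ because $x|S|\le m_u$. So (b) fails for given $x,S,I$ with probability at most $2e^{-\rho(|S|+|I|)}$. The sum over all $x,S,I$ is at most $e^{-\rho}$.

For (c), let $\omega$ be the element of $\overline T_u$ with colour $i$. Let $a(w,\omega)=x_{wu}(1+\beta_u)/c_{wu}$ for each arc $wu$, and let $a=0$ otherwise. Then $a\le4N/m_u^2$ and $Z_1\le(x^-(u)+s)/m_u\le1$, so $Z_2\le4N/m_u^2$. Take $\lambda=sm_u/(36\ell N)$ and $t=s/(3m_u)$. Each of $3\ell\lambda Z_2$, $2D$ and $t$ is at most $s/(3m_u)$, and $\lambda t\ge\rho$.

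Altogether, failure at $u$ has probability at most $(2k+2N+1)e^{-\rho}\le e^{-3\ell^2}$.

We return to the recolouring of $H$, with no coins tossed in advance. At any stage, let $\Phi_u$ be the largest conditional probability of failure at $u$ that an adversary can achieve, given the history of the tokens and ties in $X$. The actual ties of the next round are one of the adversary's options. So the new value $\Phi_u'$ has expectation at most $\Phi_u$, and the event $\Phi'_u>k^4\Phi_u$ has probability at most $k^{-4}$.

This event depends on at most $(k+1)N$ coins of the round, and each coin affects at most $2(k+1)$ such events. By the local lemma, some outcome of the round avoids all these events. Choosing such an outcome in every round, we end with $\Phi_u\le k^{4\ell}e^{-3\ell^2}<1$ for all $u$. At the end $\Phi_u$ is $0$ or $1$, so it is $0$. \hfill\rule{3mm}{3mm}

\begin{claim}\label{clm-flow}
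For the arcs that are not entangled there are weights $w_i(uv)$ with $0\le w_i(uv)\le x_{uv}y_i(uv)$ and $\sum_iw_i(uv)=x_{uv}$, such that for each colour $i$ the weights at any vertex sum to at most $1$.
\end{claim}

\begin{proof}
Fix $u$ and $x$. Let $O$ be the set of $v\in O_x(u)$ for which $uv$ is not entangled. We send $x$ units from each $v\in O$ to the colours in $F_u$. At most $xy_i(uv)$ may go from $v$ to $i$, and each colour may receive at most $(x|O|+s)/m_u$. By the max-flow min-cut theorem, this is possible provided that
\begin{equation}\label{eq-cut}
Y(S,I)\ge x|S|-(x|O|+s)\kappa,\qquad\text{where }\kappa=1-|I|/m_u,
\end{equation}
for all $S\subseteq O$ and $I\subseteq F_u$.

If $\kappa>1/4$, then (b) gives $Y(S,I)\ge x|S|(1-\kappa)-s/5$, which implies (\ref{eq-cut}). If $\kappa\le1/4$, apply (a) to $Y(S,F_u)$ and (b) to $Y(S,F_u-I)$. This gives
$$Y(S,I)\ge x|S|+\tfrac12B-(x|S|+B)\kappa-\tfrac1{10}(\kappa B+\kappa s+B),$$
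which again implies (\ref{eq-cut}).

Add these flows over all $x$. In any colour, the arcs leaving $u$ have total weight at most $(x^+(u)+\ell s)/m_u$. By (c), those entering $u$ have total weight at most $(x^-(u)+2s)/m_u$. By (\ref{eq-room}), the sum is at most $1$.
\end{proof}

\noindent{\bf Proof of Lemma \ref{lem-dec}.}
Assign each light edge of a non-entangled arc $uv$ fractionally to the colours, giving the share $w_i(uv)/x_{uv}$ to colour $i$. The load of each colour at each vertex is at most $d$.

We round by the method of Beck and Fiala \cite{BF}. Call a pair (vertex, colour) \emph{active} if its load involves at least five non-integral shares. If there are $M>0$ non-integral shares, then they belong to at most $M/2$ edges, and at most $2M/5$ pairs are active. So we can change these shares, preserving the total of each edge and the load of each active pair, until another share becomes $0$ or $1$. Repeating this assigns each edge to one colour, with all loads less than $d+4$.

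Let $B_i$ consist of the light edges assigned to $i$, together with $d$ copies of each edge of $H$ coloured $i$. Its light edges join vertices that miss $i$ and whose tokens are on opposite sides. So $B_i$ is bipartite and $\Delta(B_i)\le d+3$.

A vertex $v$ takes part in at most $\ell m_v$ ties, and each entangled arc at $v$ accounts for more than $sm_v/(48N)$ of them. So $v$ meets at most $48\ell N/s\le s$ entangled arcs. The light edges of entangled arcs can thus be split greedily into $2sd$ matchings.

We have used at most $N+2sd$ bipartite multigraphs, and their maximum degrees sum to at most $N(d+3)+2sd$. Both $N$ and $kR/N$ are $O(k^{2/3}\ell^{5/3})$, and the lemma follows. \hfill\rule{3mm}{3mm}

\section{The $\Delta\le(1-\eps)k$ case}\label{sec-exact}

Throughout this section, $0<\eps<1/2$ is fixed, $k$ is large, $\Delta(G)\le(1-\eps)k$, $\chi'(G)\le k$, and every list has $k$ colours. Implied constants depend only on $\eps$. To prove Theorem \ref{thm-main}, it suffices to colour $G$ from these lists.

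The error term of Section \ref{sec-gen} matters only on small, dense odd sets. If the lists inside such a set are nearly equal, we contract the set. If they are not, we use their differences to make the set sparser. We begin with two lemmas.

\begin{lemma}\label{lem-cross}
Assume a multigraph has $\chi'\le K$ and $\Delta\le K-\sigma$, where $\sigma>0$. Put $\varphi(U)=K|U|-2e(U)$. Assume $X$ and $Y$ are intersecting odd sets with $\varphi(X)+\varphi(Y)<2K+2\sigma$. Then $X\cap Y$ is odd, and both $\varphi(X\cap Y)$ and $\varphi(X\cup Y)$ are at most $\varphi(X)+\varphi(Y)-K$.
\end{lemma}

\begin{proof}
Every odd set has $\varphi\ge K$. Also, $\varphi(U)$ is the number of edges leaving $U$ plus $\sum_{v\in U}(K-d(v))$. Hence
$$\varphi(X)+\varphi(Y)\ge\varphi(X-Y)+\varphi(Y-X)+2\sigma|X\cap Y|,$$
so $X-Y$ and $Y-X$ cannot be odd. Thus $X\cap Y$ and $X\cup Y$ are odd, and the bounds follow from the submodularity of $\varphi$.
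\end{proof}

\begin{lemma}\label{lem-cycle}
Assume $K>2r^2t$, $K-t\le|L_i|\le K$ and $|P_i|\le K$ for $i\in\mathbb Z_r$. Then there are $c_i\in L_i$ such that $|\{c_i,c_{i+1}\}\cap P_i|\le1$ for all $i$.
\end{lemma}

\begin{proof}
Suppose every $L_i$ has at most $rt$ elements outside $P_{i-1}$ and at most $rt$ outside $P_i$. Then $|L_i-L_{i+1}|\le(2r+1)t$. So the $L_i$ have a common element, which we take as every $c_i$.

Otherwise, by symmetry, $|L_1-P_r|>rt$. Let $A_i$ be the set of choices of $c_i$ that extend to $c_{i+1},\ldots,c_r$ subject to the conditions for $P_i,\ldots,P_{r-1}$. Then $A_r=L_r$. If $A_{i+1}\not\subseteq P_i$, then $A_i=L_i$. If $A_{i+1}\subseteq P_i$, then $A_i=L_i-(P_i-A_{i+1})$. In both cases $|A_i|\ge|A_{i+1}|-t$. So $|A_1|\ge K-rt$, and we can choose $c_1\in A_1-P_r$.
\end{proof}

Put
$$n=\lceil2/\eps\rceil,\quad m=n^2+2^{n^2},\quad a_i=\tfrac1{10}(200\cdot20^n)^{-i},\quad\gamma=a_{m+1}/3.$$
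An odd set $U$ with $|U|\ge3$ is \emph{dense} if $k|U|-2e(U)\le k+k^{1-\gamma}$. The \emph{clusters} are the maximal connected unions of dense sets.

Each cluster has at most $n$ vertices. Indeed, build it by adding dense sets one at a time, each meeting and enlarging the union $X$ so far. By Lemma \ref{lem-cross}, after $i\le n$ sets, $X$ is odd and $\eps k|X|\le k|X|-2e(X)\le k+ik^{1-\gamma}$. So $|X|<n$, and the process stops before $n$ sets have been added.

Below, to \emph{colour} an edge means to fix its colour, delete the edge, and delete that colour from the adjacent lists. Contracting a set deletes the edges inside it and keeps all other edges.

\begin{claim}\label{clm-cluster}
In each cluster $W$ we can colour some edges, contract some odd sets and change some lists, so that any colouring of the new multigraph from its lists yields one of the old multigraph. Moreover, for some integer $K_W$ with $k-k^{1-3\gamma}\le K_W\le k$, the following hold afterwards.
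\begin{itemize}
\item[(i)] Edges inside $W$ have lists of size at least $K_W$. Each edge leaving $W$ has lost at most $k^{1-3\gamma}$ colours in the treatment of $W$.
\item[(ii)] Every odd $U\subseteq W$ has $2e(U)\le(K_W-k^{0.7})(|U|-1)$.
\item[(iii)] The maximum degree is still at most $(1-\eps)k$. Each contracted set $A$ had $2e(A)\ge(k-k^{1-3\gamma})(|A|-1)$ when it was contracted.
\end{itemize}
\end{claim}

\begin{proof}
A \emph{bundle} is the set of all edges between two given vertices of $W$. Bundles keep their identity under contraction. The \emph{spread} of a bundle is the mean of $|L(e)-L(e')|$ over independent random edges $e,e'$ in it. Fix a proper $k$-edge colouring of $G[W]$, ignoring the lists. We call its colour classes simply \emph{classes}. The \emph{type} of a class is the set of bundles that it meets.

Consider the spreads of the bundles and the numbers of classes of each type. These are at most $m$ numbers. So for some $i\le m$, with $a=a_i$ and $\beta=a_{i+1}$, each of them is at most $k^{1-a}$ or at least $k^{1-\beta}$. A type with at least $k^{1-\beta}$ classes is \emph{frequent}. A bundle that belongs to a frequent type is \emph{smooth} if its spread is at most $k^{1-a}$, and \emph{rough} otherwise. Fix a frequent type $M_0$. The smooth bundles of $M_0$ are the only ones whose list sizes we shall control exactly.

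\step{Step 1: making the lists in a smooth bundle equal.}
Let $b$ be smooth, with $\mu\ge k^{1-\beta}$ edges. Choose $e_0\in b$ such that the mean of $|L(e_0)-L(e)|$ over $e\in b$ is at most $k^{1-a}$. Let $P_b$ be the set of colours in $L(e_0)$ that are absent from at most $\mu/4$ lists of $b$. Call $e\in b$ \emph{wild} if $|L(e_0)-L(e)|>\mu/4$. Then $|P_b|\ge k-4k^{1-a}$, and at most $4k^{1-a}$ edges of $b$ are wild.

By Hall's theorem, any $r\ge\mu/2$ non-wild edges of $b$ can be coloured from their lists with any $r$ given colours of $P_b$. We may therefore give all non-wild edges of $b$ the list $P_b$, and permute their colours at the very end.

If $b\in M_0$, we also restore the list size. Put $j=k-|P_b|$. Reserve $j$ distinct colours outside $P_b$ for $j$ non-wild edges of $b$, from their original lists. Delete the reserved colours from all lists at the ends of $b$. Keep these $j$ edges, and add $j$ entirely new colours to the common list of the non-wild edges. In any later colouring, at most $j$ non-wild edges of $b$ get new colours. So at the end the $j$ chosen edges can take their reserved colours, and the others can take colours of $P_b$ that were used on the non-wild edges.

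Now each smooth bundle of $M_0$ has a common list of size $k$ on its non-wild edges. Every other list has lost $O(k^{1-a})$ colours.

\step{Step 2: removing the exceptional classes.}
There are $O(k^{1-a})$ classes whose type is not frequent or which contain a wild edge. We colour their edges, one class at a time. Let $K$ be the current number of classes. We maintain that the smooth bundles of $M_0$ have common lists of size exactly $K$, and that all lists inside $W$ have size between $K-O(k^{1-a})$ and $K$.

The union of a class $M$ with $M_0$ consists of common pairs of vertices, alternating paths and alternating cycles. Apply Lemma \ref{lem-cycle} to each path or cycle. The $L_i$ are the lists of the successive edges of $M$. The set $P_i$ is the list of the bundle of $M_0$ between two such edges, or is empty if that bundle is rough or does not exist. Colour the other edges of $M$ arbitrarily. Each smooth bundle of $M_0$ loses at most one colour, and every other list loses at most two. Then trim the lists to maintain the stated sizes, keeping common lists common.

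From now on $K=k-O(k^{1-a})$ is fixed. Every remaining type has at least $k^{1-\beta}/2$ classes, so every remaining bundle has at least $k^{1-\beta}/2$ edges. Rough bundles still have spread at least $k^{1-\beta}/2$. Call an odd set $U\subseteq W$ with $|U|\ge3$ \emph{tight} if every class has $(|U|-1)/2$ edges in $U$. If such a set is not tight, then
\begin{equation}\label{eq-loose}
2e(U)\le K(|U|-1)-k^{1-\beta}.
\end{equation}

\step{Step 3: contracting tight sets with nearly equal lists.}
Start with $\alpha=a/2$. We maintain that all lists inside $W$ have size at least $K-k^{1-\alpha}$, and that edges leaving $W$ have lost at most $k^{1-\alpha}$ colours. Put $J=k^{1-\alpha/10}$. The value of $\alpha$ will be divided by $20$ at most $n$ times, so $\alpha\ge100\beta$ throughout. In particular, rough bundles keep spread at least $k^{1-\beta}/3>J$.

Suppose $A$ is tight, and the intersection $P$ of all lists inside $A$ has $K-j$ colours, where $j\le J$. Then all bundles in $A$ are smooth. The bundles of $M_0$ inside $A$ cover all vertices of $A$ except one, say $z$. Each of them has exactly $j$ colours outside $P$. Use these colours for its edges in $j$ fixed classes of type $M_0$. Delete the colours used from the lists of all edges that leave $A$ at a vertex other than $z$. Then contract $A$.

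Any colouring of the contracted multigraph extends to $A$. To see this, note that the edges leaving $A$ have distinct colours. Each of the other $K-j$ classes, restricted to $A$, misses exactly one vertex of $A$. Let $d_A(v)$ be the degree of $v$ inside $A$. At least $K-j-d_A(v)$ of these classes miss $v$, while at most $(1-\eps)k-d_A(v)$ edges leave $A$ at $v$. So there is a bijection from $P$ to these classes such that each colour of $P$ on an edge leaving $A$ at $v$ goes to a class missing $v$. This colours the remaining edges of $A$.

The new vertex has degree at most $(1-\eps)k|A|-K(|A|-1)\le(1-\eps)k$. Each class is still a matching, and (\ref{eq-loose}) persists. A bundle of $M_0$ can leave $A$ only at $z$, so it loses no colour. Other lists lose at most $nJ$ colours. We replace $\alpha$ by $\alpha/20$ and repeat, until there is no such set $A$.

Now let $A$ be any remaining tight set. Choose one edge at random from each bundle in $A$, independently. Then
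\begin{equation}\label{eq-differ}
\mathbb E\,\big|\{\text{colours in some but not all of the chosen lists}\}\big|\ge J/2 .
\end{equation}
If all bundles in $A$ are smooth, this holds because the lists have size at least $K-k^{1-\alpha}$ and fewer than $K-J$ common colours. Otherwise, take a rough bundle and any other bundle of $A$. By the triangle inequality, the expected size of the symmetric difference of their chosen lists is at least the spread of the rough bundle.

\step{Step 4: making the remaining tight sets sparser.}
Put $p=k^{-\alpha/3}$. If there is no tight set, go to the last paragraph of this step. For a set $F$ of bundles, let $\nu(F)$ be its matching number, and let $x(F)$ be its number of edges divided by $K$.

Let $A$ be a minimal tight set, and let $F$ be a non-empty proper subset of its bundles. Then
\begin{equation}\label{eq-gain}
\nu(F)-x(F)\ge k^{-\beta}/2 .
\end{equation}
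Indeed, by the Tutte--Berge formula there are $X\subseteq A$ and odd sets $C_i\subseteq A$ of size at least $3$, such that each bundle of $F$ meets $X$ or lies in some $C_i$, and $\nu(F)=|X|+\sum(|C_i|-1)/2$. A vertex of $X$ contributes at least $\eps/2$ to $\nu(F)-x(F)$. A set $C_i\ne A$ contributes at least $k^{-\beta}/2$, by (\ref{eq-loose}). If $C_i=A$, a bundle outside $F$ contributes at least $k^{-\beta}/2$.

Activate each colour independently with probability $p$. For each activated colour $c$, choose independently and uniformly a class $M$, a minimal tight set $A$, and an edge $e_b$ in each bundle $b$. Let $F_c=\{b:c\in L(e_b)\}$, and let $F$ be the part of $F_c$ inside $A$. At most one edge of $M$ leaves $A$. Take a maximum matching of $F$ that avoids the end of this edge, if there is one. Add the bundles of $F_c$ that meet $M$ and are not inside $A$. The result is a matching, and we \emph{offer} $c$ to $e_b$ for each bundle $b$ in it.

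Fix $A$ and $F$. For $v\in A$, let $h_v$ be the proportion of classes whose restriction to $A$ misses $v$. Let $o_v$ be the proportion with an edge leaving $A$ at $v$. The degree bound gives $o_v\le h_v-\eps/2\le(1-\eps/2)h_v$. With $\lambda_v=\nu(F)-\nu(F-v)\ge0$, we have $x(F)\le\nu(F)-\sum h_v\lambda_v$. So the expected number of offers of $c$ inside $A$ is
$$\nu(F)-\sum_vo_v\lambda_v\ \ge\ x(F)+\frac\eps2\big(\nu(F)-x(F)\big).$$
Each bundle $b\in F_c$ not inside $A$ gets an offer with probability $x(\{b\})$.

Let $U$ be tight. By Lemma \ref{lem-cross}, a minimal tight set either lies in $U$ or shares at most one vertex with it. At least one of the at most $2^n$ minimal tight sets lies in $U$. Sum over all colours and use (\ref{eq-differ}) and (\ref{eq-gain}). The expected number of offers inside $U$ is at least
$$p(K-k^{1-\alpha})\frac{|U|-1}2+p\,\frac{\eps k^{-\beta}J}{2^{n+3}}\ \ge\ pK\frac{|U|-1}2+3k^{1-\alpha/2}.$$

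This number of offers is a sum of independent bounded terms and has variance $O(k)$. A given colour is offered to a given edge with probability at most $2pk^{\beta-1}$. So the expected number of pairs of offers made to the same edge is $O(p^2k^{1+2\beta})=o(k^{1-\alpha/2})$. By the inequalities of Chebyshev, Markov and Chernoff, there is an outcome with the following two properties.
\begin{itemize}
\item In each tight set $U$, at least $pK(|U|-1)/2+k^{1-\alpha/2}$ distinct edges get an offer.
\item Each of the $O(k)$ edges meeting $W$ has at most $p|L(e)|+k^{0.6}$ activated colours in its list.
\end{itemize}
Colour each edge that got an offer with one of the colours offered to it.

Put $K_W=\lfloor K-pK-k^{1-\alpha}-k^{0.6}\rfloor$. Then (i) and (iii) hold. For tight sets, (ii) holds because $k^{1-\alpha/2}$ is much larger than $k^{1-\alpha}+k^{0.7}$. For the other odd sets it follows from (\ref{eq-loose}).
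\end{proof}

Apply Claim \ref{clm-cluster} to all clusters, and call the result $G'$. An edge of $G'$ is \emph{outer} if it is not inside a cluster. Outer edges have lists of size at least $k-2k^{1-3\gamma}$. We colour $G'$ by Lemma \ref{lem-bip}, choosing the subgraphs so that outer edges need fewer colours than the others. Put
$$q=\lceil\sqrt k\rceil,\qquad d=\lceil k^{1/2-2\gamma}\rceil,\qquad T=qd,\qquad K_0=k-T.$$

By (ii) and Theorem \ref{thm-scheide}, each cluster $W$ has a proper edge colouring with $K'_W=\lceil K_W-k^{0.7}\rceil$ colours. Each $v\in W$ is missed by at least $\eps k/2$ of its colour classes, and there are boundedly many types. So some type $M_v$ that misses $v$ has at least $T$ classes.

Let $q_W=\lceil(K'_W-K_0)/d\rceil$, so that $1\le q_W\le q$. For each $j\le q_W$, choose $v\in W$ uniformly at random, and put $d$ unused classes of type $M_v$ into a subgraph $B_j$. Do this independently for all $W$ and $j$. Each $B_j$ is bipartite and has maximum degree at most $d$.

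For an outer edge, each $B_j$ avoids both its ends with probability at least $1/n^2$, independently for different $j$. By Chernoff's bound, fewer than $q/(2n^2)$ of them do so with probability $e^{-\Omega(\sqrt k)}$. This event shares random choices with $O(k)$ others of its kind. By the local lemma, we may assume that for every outer edge, at least $q/(2n^2)$ of the $B_j$ avoid both its ends.

Let $G''$ be obtained from $G'$ by deleting $B_1,\ldots,B_q$. We check that $\Gamma(G'')\le K_0$. Let $U'$ be an odd set with $|U'|\ge3$.
\begin{itemize}
\item If $U'$ lies in a cluster, then at most $K_0$ colour classes remain there.
\item If $|U'|>n$, then $2e(U')\le(1-\eps)k|U'|\le K_0(|U'|-1)$.
\item Otherwise, $U'$ arises by contraction from an odd set $U$ of $G$ which is not dense and has at most $n^2$ vertices. By (iii),
\begin{align*}
2e_{G''}(U')&\le k(|U|-1)-k^{1-\gamma}-(k-k^{1-3\gamma})(|U|-|U'|)\\
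&\le k(|U'|-1)-k^{1-\gamma}/2\ \le\ K_0(|U'|-1).
\end{align*}
\end{itemize}
Thus $\chi'(G'')\le K_0$ by Theorem \ref{thm-scheide}.

By Lemma \ref{lem-dec}, $G''$ is a union of $O(k^{0.68})$ bipartite multigraphs whose maximum degrees sum to at most $K_0+O(k^{0.68})$. Apply Lemma \ref{lem-bip} to these together with $B_1,\ldots,B_q$. An edge inside a cluster $W$ needs a list of size at most
$$K_0+q_Wd+O(k^{0.68})\le K_W-k^{0.7}+O(k^{0.68})\le K_W.$$
An outer edge needs a list of size at most
$$K_0+T-\frac T{2n^2}+O(k^{0.68})\le k-2k^{1-3\gamma}.$$
Hence $G'$ can be coloured from its lists, and by Claim \ref{clm-cluster} so can $G$. Theorem \ref{thm-main} is proved.

\end{document}
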